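\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[all]{xy}
\usepackage[hidelinks]{hyperref}

\title{On the monodromy Torelli problem \\ for Calabi--Yau 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand \C {\mathbb C}
\newcommand \F {\mathbb F}
\renewcommand \O {\mathcal O}
\renewcommand \P {\mathbb P}
\newcommand \Q {\mathbb Q}
\newcommand \Z {\mathbb Z}
\renewcommand \phi {\varphi}
\DeclareMathOperator \Hom {Hom}
\DeclareMathOperator \Pic {Pic}
\DeclareMathOperator \Sp {Sp}
\DeclareMathOperator \SL {SL}
\DeclareMathOperator \PGL {PGL}
\DeclareMathOperator \Fil {Fil}

\newtheorem* {main_thm*} {Main Theorem}
\newtheorem {thm} {Theorem} [section]
\newtheorem {prop} [thm] {Proposition}
\newtheorem {lem} [thm] {Lemma}
\newtheorem {cor} [thm] {Corollary}
\theoremstyle {remark}
\newtheorem {rmk} [thm] {Remark}
\newtheorem* {rmks*} {Remarks}
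\renewcommand \labelenumi {(\alph{enumi})}

\begin{document}
\maketitle

\begin{abstract}
Smooth Calabi--Yau Weierstrass models over Halphen surfaces of index 6 are simply connected, with torsion-free cohomology and $h^{1,1} = h^{2,1} = 11$. We show that a general one belongs to a set of twelve, no two of them birational, whose integral Hodge structures are identified by \emph{parallel transport}. Thus the period map on a connected component of Teichm\"uller space need not be even generically injective, and the analogue of Verbitsky's Torelli theorem fails for Calabi--Yau 3-folds. Using categorical enumerative invariants, we show that it fails even up to derived equivalence.
\end{abstract}

\section*{Introduction}

Two deformation equivalent Calabi--Yau 3-folds\footnote{That is, complex projective manifolds of dimension 3 with $K = 0$ and $b_1 = 0$.} $X$ and $Y$ can have the same periods in three increasingly strong senses:
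\begin{enumerate}
\item[(i)] There is a Hodge isometry $H^3(X,\Q) \cong H^3(Y,\Q)$.
\item[(ii)] There is one that identifies the integral lattices.
\item[(iii)] There is one given by parallel transport in a smooth projective family.
\end{enumerate}
A Torelli theorem would deduce from one of these that $X$ and $Y$ are isomorphic, or birational, or at least derived equivalent. Birational implies derived equivalent by Bridgeland \cite{bridgeland}, and derived equivalent implies (ii) by an observation of Addington; see \cite[Prop.~2.1]{or}.

For general quintics, Voisin \cite{voisin} proved that (ii) implies isomorphism. In other families it does not, by Szendr\H oi \cite{balazs_birational}. Nor does it imply birationality, by Ottem and Rennemo \cite{or} and Borisov, C\u ald\u araru, and Perry \cite{bcp}. All of these counterexamples are derived equivalent, and Ottem and Rennemo asked whether (ii) forces this \cite[\S1.2]{or}. The non-simply connected 3-folds of Aspinwall and Morrison \cite{am,balazs} were expected to give a negative answer, until Addington and Tighe \cite{at} found that they satisfy (i) but not (ii).

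Condition (iii) is the one that repairs the Torelli theorem for hyperk\"ahler manifolds. There an integral Hodge isometry on $H^2$ does not imply birationality \cite{namikawa}, but one given by parallel transport does, by Verbitsky \cite{verbitsky}. Ottem and Rennemo raised the possibility of a similar theorem for Calabi--Yau 3-folds \cite[\S1.3]{or}. Such a \emph{monodromy} Torelli theorem holds for the mirror quintic, by Usui \cite{usui} generically and by Filip \cite{filip} everywhere, and it is asserted for Calabi--Yau manifolds in general in the preprints \cite{lst,ls}. We will show that the strongest of the three hypotheses does not give even the weakest of the three conclusions:

\begin{main_thm*}
There is a connected component of the moduli space of polarized Calabi--Yau 3-folds whose members are simply connected, with torsion-free integral cohomology and $h^{1,1} = h^{2,1} = 11$, and whose general member $X_1$ is accompanied by members $X_2, \dotsc, X_{12}$ with the following properties.
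\begin{enumerate}
\item For all $i$ and $j$ there is a path from $X_i$ to $X_j$, in a smooth projective family, along which parallel transport $H^*(X_i,\Z) \to H^*(X_j,\Z)$ is an isomorphism of polarized Hodge structures in every degree.
\item No two of $X_1, \dotsc, X_{12}$ are birational.
\item If $X_1$ is very general, then no two of $X_1$, $X_2$, $X_3$ are derived equivalent.
\end{enumerate}
\end{main_thm*}

Carrying a marking of $X_1$ along the paths in (a), we get twelve points with the same period in one connected component of the space of marked, polarized 3-folds. This is so whether a marking means a basis of cohomology (Torelli space) or a diffeomorphism up to isotopy (Teichm\"uller space). In particular, the injectivity asserted in \cite{lst,ls} cannot hold for all Calabi--Yau manifolds. Part (c) also answers the question of \cite{or,at}, with no help from a fundamental group. Brauer twists cannot account for the example either, since $\operatorname{Br}(X_i) = H^3(X_i,\Z)_\text{tors} = 0$.

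\begin{rmks*} \
\begin{enumerate}
\item Parts (a) and (b) rest only on classical results. Part (c) also uses theorems from preprints of Amorim and Tu \cite{amorim_tu} and Shen and Tu \cite{shen_tu}, which we state as Theorem \ref{cei}.
\item We expect all twelve derived categories to be different, but our argument does not show it. We also leave open the case of Picard rank 1.
\end{enumerate}
\end{rmks*}

Our 3-folds are Weierstrass models over rational elliptic surfaces $S$ with a fiber of multiplicity 6, so they are logarithmic transforms of special fiber products of Schoen \cite{schoen}. The closest earlier construction that we know is Uehara's \cite{uehara}: he used fiber products of rational elliptic surfaces with multiple fibers to get derived equivalent, non-birational 3-folds of Kodaira dimension 1.

Twelve surfaces $S$ share each general Jacobian, and the resulting 3-folds become biholomorphic when the multiple fiber is removed. Because $1 - e^{2\pi i/6}$ is a unit, that fiber leaves no trace on $H^3(-,\Z)$, as we see in \S\ref{cohomology}. This gives the Hodge isometries. They normalize a group of Picard--Lefschetz transformations, which by \S\ref{monodromy} is its own normalizer, so they are given by parallel transport.

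For (c) we follow a suggestion in \cite{at} and use the genus-1 categorical enumerative invariant, but we never have to compute it. Fang and Lu \cite{fl} observed that the genus-1 holomorphic anomaly equation forbids complete non-isotrivial families of Calabi--Yau 3-folds with $\chi > -24$. In \S\ref{end} we write down a complete curve of Jacobians, near each point of which \emph{one} of the twelve 3-folds stays smooth. If all twelve had the same derived category, their invariants would glue along the curve, and the argument of Fang and Lu would give a contradiction.


\section{Weierstrass 3-folds over Halphen surfaces}

\subsection{Preliminaries}

By a \emph{Halphen surface} we will mean a smooth projective rational surface $S$ with a relatively minimal genus-1 fibration $f\colon S \to \P^1$ whose only multiple fiber is $f^{-1}(\infty) = 6F$, where $F$ is irreducible, hence smooth or nodal. We write $S_t = f^{-1}(t)$ and $S^\circ = S \setminus F$. We need the following standard facts; see \cite[\S2]{cd}, \cite[Ch.~4]{cdl}, and \cite[Ch.~I]{fm}.
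\begin{enumerate}
\item[(H1)] We have $F \in \lvert -K_S \rvert$, and $h^0(nF) = 1 + \lfloor n/6 \rfloor$ for $n \ge 0$. Halphen surfaces are exactly the iterated blow-ups of $\P^2$ at nine smooth points $p_1, \dotsc, p_9$, repetitions allowed, of an irreducible smooth or nodal cubic $F$, such that $\O_F(3)(-\sum p_i)$ has order 6.
\item[(H2)] The Jacobian $J \to \P^1$ is a rational elliptic surface with a section. Over $\C$ it is \'etale locally isomorphic to $S$, and its fiber $E$ at $\infty$ has the same Kodaira type as $F$.
\item[(H3)] Conversely, let $J$ be a rational elliptic surface with a section, whose fiber $E$ at $\infty$ has type $\mathrm I_0$ or $\mathrm I_1$. The torsors under $J$ that are locally trivial away from $\infty$ form a group isomorphic to $H_1(E,\Q/\Z)$. The elements of order 6 give the Halphen surfaces with Jacobian $J$.
\item[(H4)] If $E$ is smooth, the surface given by $\tau \in E[6]$ is the logarithmic transform of $J$ by $\tau$. In particular $F \cong E/\langle \tau \rangle$, and $S^\circ$ is biholomorphic over $\C$ to $J \setminus E$, by a map that trivializes the torsor.
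\end{enumerate}
Suppose that $E$ is smooth and $J$ is not isotrivial. Then $\tau$ and $\tau'$ give isomorphic surfaces over $\P^1$ if and only if $\tau' = \pm\tau$, so the Halphen surfaces with Jacobian $J$ are indexed by the twelve cyclic subgroups $A \subset E$ of order 6. The subgroup is locally constant in families, because it can be read off from the topology: it is $H_1(F,\Z)/H_1(S_t,\Z)$, where $S_t$ is a fiber in a tubular neighborhood of $F$.

Let $N$ be the variety of tuples $(F, p_1, \dotsc, p_9, u, s)$, where $F$ and the $p_i$ are as in (H1), and
\[ u \in H^0(-K_S) \setminus 0, \qquad s \in H^0(-6K_S) \setminus \C u^6. \]
Given such a tuple we take $f = s/u^6$. The 2-form $u^{-1}$ on $S^\circ$ can be written as $df \wedge \omega$, where $\omega$ generates the relative dualizing sheaf. For each smooth fiber there are unique numbers $g_2(t)$ and $g_3(t)$ such that $(S_t,\omega)$ is isomorphic to
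\begin{equation} \label{jacobian}
y^2 = x^3 + g_2(t)\, x + g_3(t)
\end{equation}
with its differential $dx/y$. By (H2), $\omega$ generates the Hodge bundle of $J$ over $\C$, so \eqref{jacobian} is a minimal Weierstrass equation of $J$. Thus $g_2$ and $g_3$ are polynomials of degrees at most 4 and 6. The pair $(g_2,g_3)$ lies in the Zariski open set $W \subset \C^{12}$ where \eqref{jacobian} is minimal and $\Delta := 4g_2^3 + 27g_3^2$ has degree 11 or 12.

\begin{lem} \label{parameters}
The variety $N$ is smooth and irreducible of dimension 20. The map $N \to W$ is a flat, surjective morphism, and each fiber is a countable union of 8-dimensional $\PGL_3$-orbits.
\end{lem}
\begin{proof}
The point $p_9$ is determined by $p_1, \dotsc, p_8$, which are arbitrary, and an element of order 6 in $\Pic^0(F)$. These elements form a variety that is \'etale over the 9-dimensional space of cubics, and it is connected because the monodromy group $\SL_2(\Z)$ permutes them transitively. The sections $u$ and $s$ range over open subsets of vector bundles of ranks 1 and 2. This gives the first claim.

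The numbers $g_2(t)$ and $g_3(t)$ are regular functions on the open subset of $N \times \C$ where $S_t$ is smooth, so by interpolation their coefficients are regular on $N$. By (H3), each point of $W$ comes from at least one and at most finitely many triples $(S,u,s)$ up to isomorphism. Each $S$ can be blown down to $\P^2$ in at most countably many ways modulo $\PGL_3$, and the stabilizer of $F$ in $\PGL_3$ is finite. So the fibers are as claimed. Their dimension is $20 - 12$ and both varieties are smooth, so the map is flat.
\end{proof}

\subsection{Description of the family}

Given a point $m \in N \times \C$ with last coordinate $a$, let $p\colon X_m \to S$ be the Weierstrass model
\begin{equation} \label{X}
y^2 = x^3 + a u^4 x + s,
\end{equation}
where $x$ and $y$ take values in $-2K_S$ and $-3K_S$. It is projective, with trivial canonical bundle. Let $\sigma$ be the zero section, let $\tilde F = p^{-1}(F)$, and let $\pi = f \circ p$.

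Along $F$ we have $u = 0$ and $s \ne 0$, so $p$ is smooth there. Away from $F$ we trivialize $-K_S$ using $u$, and get
\[ X^\circ := X_m \setminus \tilde F = R \times_\C S^\circ, \]
where $R \to \C$ is the smooth surface whose fiber $R_t$ is the projective cubic $y^2 = x^3 + ax + t$. So $X_m$ is smooth provided that $R$ and $S^\circ$ have no critical value in common. Accordingly we define
\[ B = \{ (g_2,g_3,a) \in W \times \C : \Delta(t) \text{ and } 4a^3 + 27t^2 \text{ have no common root} \}, \]
let $M \subset N \times \C$ be its preimage, and let $\rho\colon M \to B$ be the projection. The $X_m$ form a smooth projective family over the smooth, connected, 21-dimensional variety $M$.

Let $B^\circ \subset B$ be the open set where $a \ne 0$ and $\Delta$ has twelve distinct roots, and let $M^\circ$ be its preimage. Up to isomorphism $X_m$ depends only on $(S,f,a)$. So over $b \in B^\circ$ we have twelve 3-folds $X_{b,A}$, one for each cyclic subgroup $A \subset E$ of order 6.

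\subsection{Integral cohomology} \label{cohomology}

Let $m \in M^\circ$ and $X = X_m$. The complement of the zero section in $R$ is $\C^2$, mapping to $\C$ by $t = y^2 - x^3 - ax$, so
\[ U := X^\circ \setminus \sigma = \C^2 \times_\C S^\circ. \]
Both factors are Lefschetz fibrations, the first with critical values $q_1, q_2$ and the second with critical values $t_1, \dotsc, t_{12}$. Let $\gamma$ be an embedded arc from some $q_i$ to some $t_j$ that misses the other critical values. The fiber product of the two Lefschetz thimbles over $\gamma$ is a 3-sphere $\Sigma_\gamma \subset U$, whose homology class is well-defined up to sign. We call it a \emph{matching sphere}.

After a diffeomorphism of the plane, we may draw $q_1, q_2$ from top to bottom on one vertical line, and $t_1, \dotsc, t_{12}$ from top to bottom on another to its right. Choose a base point $t_0$ between the lines. Straight paths from $t_0$ give vanishing cycles $\epsilon_1, \epsilon_2$ on $R_{t_0}$ and $\delta_1, \dotsc, \delta_{12}$ on $S_{t_0}$. We have $\langle \epsilon_1, \epsilon_2 \rangle = \pm 1$, because the first fibration is a morsification of a cusp. By Moishezon's normal form \cite[Part~II]{moishezon}, applied to $J$, we can choose the diffeomorphism so that the $\delta_j$ alternate between the two members of a basis of $H_1(S_{t_0},\Z)$. Let $\Sigma_{ij}$ be the matching sphere over the segment from $q_i$ to $t_j$.

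\begin{prop} \label{topology}
For all $m \in M$, the 3-fold $X = X_m$ is simply connected, its integral cohomology is torsion-free, $h^{1,1} = h^{2,1} = 11$, and $\Pic X = \Z\sigma \oplus p^* \Pic S$. For $m \in M^\circ$, the map $H_3(U,\Z) \to H_3(X,\Z)$ is an isomorphism, and the 24 classes $\Sigma_{ij}$ form a basis.
\end{prop}
\begin{proof}
For the topological statements we may assume that $m \in M^\circ$. Let $R' \subset \C^2$ be the fiber over $t_0$. The fibration $S^\circ$ is trivial over the half-plane to the left of $t_0$, and $\C^2$ is trivial over the one to the right. So we have a homotopy equivalence of pairs
\[ (\C^2 \times S^\circ,\ U) \simeq (\C^2, R') \times (S^\circ, S_{t_0}). \]
Up to homotopy, the two pairs on the right are obtained by attaching 2 and 12 thimbles. Thus $\C^2 \times S^\circ \simeq S^\circ$ is obtained from $U$ by attaching 24 cells of dimension 4, whose boundaries are the $\Sigma_{ij}$. Moreover $S^\circ$ is homotopy equivalent to a 2-complex of Euler characteristic 12, which is simply connected because the $\delta_j$ generate $\pi_1(S_{t_0})$. Hence
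\[ \pi_1(U) = 0, \qquad H_2(U) \cong H_2(S^\circ) \cong \Z^{11}, \qquad H_3(U) = \textstyle\bigoplus \Z\Sigma_{ij}. \]
Since $U$ is Zariski open in $X$, we get $\pi_1(X) = 0$. The Thom isomorphism $H_k(X^\circ,U) \cong H_{k-2}(S^\circ)$ shows that $H_3(U) \to H_3(X^\circ)$ is surjective and that $H_2(X^\circ) \cong \Z^{12}$.

Next we restore the multiple fiber. The map $\tilde F \to F$ is a fiber bundle with a section, whose fiber is the elliptic curve $\C/\Z[\zeta]$, where $\zeta = e^{2\pi i/6}$. Its monodromy group is generated by $\zeta$, because $K_S|_F$ has order exactly 6. Since $1-\zeta$ is a unit in $\Z[\zeta]$, the map $H_1(\tilde F) \to H_1(F)$ is an isomorphism. Now $p$ gives a map between the exact sequences of the pairs $(X,X^\circ)$ and $(S,S^\circ)$:
\[ \xymatrix@C=1em{
H_3(X^\circ) \ar[r] & H_3(X) \ar[r] \ar[d] & H_1(\tilde F) \ar[r] \ar[d]^\cong & H_2(X^\circ) \ar[r] \ar[d] & H_2(X) \ar[r] \ar[d] & \Z \ar[r] & 0 \\
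& 0 \ar[r] & H_1(F) \ar[r] & H_2(S^\circ) \ar[r] & H_2(S).
} \]
Because $H_2(S)$ is free, $H_1(F) \to H_2(S^\circ)$ is split injective, and therefore so is $H_1(\tilde F) \to H_2(X^\circ)$. It follows that $H_2(X) \cong \Z^{11}$ and that $H_3(U) \to H_3(X)$ is surjective. Every fiber of $\pi$ has Euler characteristic 0, so $\chi(X) = 0$ and $b_3(X) = 24$. Thus the surjection is an isomorphism. Poincar\'e duality gives the absence of torsion, and $h^{2,0} = h^{1,0} = 0$ gives the Hodge numbers.

Finally, $\Z\sigma \oplus p^*\Pic S$ has rank 11. Restricting to a fiber of $p$ and then to $\sigma$, we see that it is saturated in $\Pic X = H^2(X,\Z)$.
\end{proof}

From now on we identify $H_3(X,\Z)$ with $H^3(X,\Z)$.

\subsection{Intersection numbers and monodromy} \label{monodromy}

For $m \in M^\circ$, let $\Gamma_m \subset \Sp(H^3(X_m,\Z))$ be the group generated by the transvections $T_v(w) = w + \langle w, v \rangle v$ as $v$ runs over \emph{all} matching spheres. We will study it using the following result.

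\begin{thm}[Janssen \cite{janssen}; see {\cite[Thm.~3]{beauville}}] \label{janssen_thm}
Let $L$ be a unimodular skew-symmetric lattice, let $\mathcal V \subset L$ be a generating set, and let $\Gamma$ be the group generated by the $T_v$ for $v \in \mathcal V$. Suppose that $\mathcal V$ is a single $\Gamma$-orbit, that it contains two elements with product 1, and that it contains six elements whose intersection graph mod 2 is the Dynkin diagram $E_6$. Then $\Gamma$ is either $\Sp(L)$ or the stabilizer of a quadratic refinement $L/2L \to \F_2$ of the pairing.
\end{thm}

\begin{prop} \label{gamma}
The group $\Gamma_m$ is contained in the monodromy group of the family over $M$. It has finite index in $\Sp(H^3(X_m,\Z))$, and it is its own normalizer there.
\end{prop}
\begin{proof}
Fix $S$, $u$, and the coordinate $t$. If we vary $a$ and replace $s$ by $s + cu^6$, then the $t_j$ stay fixed and the $q_i$ become $-c \pm \sqrt{-4a^3/27}$. For $a \ne 0$ this gives a covering of the space of pairs of distinct points in $\C$. So given an arc $\gamma$ from $q_i$ to $t_j$, we can let $q_i$ move in a thin disc around $\gamma$ while the other thirteen points stay fixed. When $q_i$ reaches $t_j$ the 3-fold acquires a single node. The local equation of the family is
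\[ z_1^2 + z_2^2 + q_i = z_3^2 + z_4^2 + t_j, \]
and the vanishing cycle is $\Sigma_\gamma$. The first claim now follows from the Picard--Lefschetz formula.

Next we find the intersection numbers of the $\Sigma_{ij}$ up to sign, as in Gabrielov's calculation for sums of singularities \cite{gabrielov}. Two thimbles that leave one critical point in different directions meet transversely there. So segments with a common endpoint give
\[ \langle \Sigma_{ij}, \Sigma_{il} \rangle = \pm \langle \delta_j, \delta_l \rangle, \qquad \langle \Sigma_{1j}, \Sigma_{2j} \rangle = \pm \langle \epsilon_1, \epsilon_2 \rangle = \pm 1. \]
The segments $q_1 t_j$ and $q_2 t_l$ are disjoint if $j < l$, so the spheres are disjoint. If $j > l$ the segments cross once, giving
\[ \langle \Sigma_{1j}, \Sigma_{2l} \rangle = \pm \langle \epsilon_1, \epsilon_2 \rangle \langle \delta_j, \delta_l \rangle. \]
Write $v_{2j-2+i} = \Sigma_{ij}$. Then $\langle v_k, v_{k+1} \rangle = \pm 1$ for all $k$, and for $k,l \le 6$ the number $\langle v_k, v_l \rangle$ is odd exactly when $\lvert k-l \rvert$ is 1 or 2.

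Let $\Gamma \subset \Gamma_m$ be generated by the $T_{v_k}$. Two consecutive generators act on the span of $v_k$ and $v_{k+1}$ as $\SL_2(\Z)$, so all the $\pm v_k$ lie in one $\Gamma$-orbit $\mathcal V$, and the transvections in $\mathcal V$ generate $\Gamma$. Mod 2, the sum of two elements of $\mathcal V$ with odd product is again in $\mathcal V$. So $\mathcal V$ contains elements congruent to the following six, whose intersection graph mod 2 is as shown:
\[ \xymatrix@R=1em@C=1em{
v_6 \ar@{-}[r] & v_4 \ar@{-}[r] & v_2 \ar@{-}[r] \ar@{-}[d] & v_2 + v_4 + v_5 \ar@{-}[r] & v_1 + v_2 + v_4 + v_5 \\
& & v_2 + v_3
} \]
By Proposition \ref{topology} and Theorem \ref{janssen_thm}, $\Gamma_m$ contains the stabilizer of a quadratic refinement. The group $\Sp_{24}(\Z)$ acts 2-transitively on the refinements with a given Arf invariant \cite[\S7.7]{dm}, so this stabilizer is a maximal subgroup of finite index and is not normal. Hence $\Gamma_m$ is either the stabilizer or the whole group, and in both cases it is its own normalizer.
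\end{proof}


\section{The Torelli counterexample}

\subsection{Birational maps}

\begin{prop} \label{birational}
Let $m, m' \in M$ be points at which $F$ and $F'$ are smooth. If $X_m$ and $X_{m'}$ are birational, then there are a constant $\lambda \in \C^*$ and an isomorphism $S \cong S'$ under which $f' = \lambda f$ and $a'^3 = \lambda^2 a^3$.
\end{prop}
\begin{proof}
A birational map of Calabi--Yau 3-folds is an isomorphism in codimension 1. Let $D$ be the class on $X_m$ that corresponds to $\tilde F'$. Then $h^0(D) = 1$, $h^0(6D) = 2$, and $\lvert 6D \rvert$ has no fixed component. Write $D = k\sigma + p^*L$, where $k \ge 0$ because $D$ is effective. Since $\sigma$ is not a fixed component, $6D|_\sigma = 6L - 6kF$ is effective. If $k > 0$, then
\[ p_* \O(6D) = \O(6L) \oplus \bigoplus_{j=2}^{6k} \O(6L - jF) \]
has at least six summands, each with a non-zero section, which is impossible.

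So $D = p^*L$, and $L$ is nef. Riemann--Roch gives
\[ 1 = h^0(L) \ge 1 + \tfrac12 (L^2 + L \cdot F), \]
so $L^2 = L \cdot F = 0$. By the Hodge index theorem $L$ is a multiple of the primitive class $F$, and $h^0(6L) = 2$ forces $L = F$. Thus the birational map intertwines $\pi$ and $\pi'$, up to an automorphism $\alpha$ of $\P^1$ that fixes $\infty$.

Use $\alpha$ to identify the generic points $\eta$ of the two bases. The generic fibers are torsors under Abelian surfaces, so the birational map is an isomorphism
\[ R_\eta \times S_\eta \cong R'_\eta \times S'_\eta. \]
At $\infty$ the curves $R_\eta$ and $R'_\eta$ have additive reduction, while $J_\eta$ and $J'_\eta$ have good reduction. So there are no non-zero homomorphisms from the former to the latter over $\C(t)$, and our isomorphism descends to an isomorphism $S_\eta \cong S'_\eta$. By relative minimality we get $S \cong S'$ with $f' = \alpha \circ f$.

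The map $\alpha$ matches the points of bad reduction of the Abelian surfaces, and also those of $J$ and $J'$. So it matches the remaining ones, taking $\{\pm\sqrt{-4a^3/27}\}$ to $\{\pm\sqrt{-4a'^3/27}\}$. Hence $\alpha(t) = \lambda t$ and $a'^3 = \lambda^2 a^3$.
\end{proof}

\begin{cor} \label{good_set}
There is a dense Zariski open set $B^* \subset B^\circ$ such that $\rho$ is smooth over $B^*$, the Kodaira--Spencer map is surjective at every point of $\rho^{-1}(B^*)$, and for $b \in B^*$ no two of the twelve 3-folds $X_{b,A}$ are birational.
\end{cor}
\begin{proof}
The first condition can be met by generic smoothness. The third holds whenever the roots of $\Delta$ have non-zero sum, because this forces $\lambda = 1$ in Proposition \ref{birational}.

By the same proposition, the points of $M^\circ$ that give one isomorphism class of 3-folds lie in countably many subvarieties of dimension at most 10: eight for $\PGL_3$, one for $u$, and one for $\lambda$. So the local maps from $M^\circ$ to Kuranishi spaces have generic rank at least $21 - 10 = h^{2,1}$. The locus where the Kodaira--Spencer map is not surjective is therefore a proper closed subvariety. It is $\PGL_3$-invariant, so its image has dimension at most $20 - 8 < \dim B$.
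\end{proof}

The moduli stack of polarized Calabi--Yau 3-folds is smooth, so $M$ dominates one of its connected components. This is the component in the Main Theorem. Its general member is $X_{b,A}$ for some $b \in B^*$, and we take $X_1, \dotsc, X_{12}$ to be the twelve 3-folds over $b$. We have just proved part (b).

\subsection{Analysis of \texorpdfstring{$H^3(-,\Z)$}{H3(-,Z)}}

Let $m, m' \in M^\circ$ lie over the same point of $B^\circ$. By (H4) there is a biholomorphism $S^\circ \cong S'^\circ$ over $\C$ that takes $\omega$ to $\omega'$. It induces a biholomorphism $U \cong U'$, which matches the restrictions of the holomorphic volume forms
\[ \Omega = \frac{dx}y \wedge dt \wedge \omega \]
of $X_m$ and $X_{m'}$. By Proposition \ref{topology} we get an isomorphism
\[ \phi\colon H^3(X_m,\Z) \to H^3(X_{m'},\Z). \]
It is an isometry, because intersection numbers of compact cycles can be computed in $U$. It takes $[\Omega]$ to $[\Omega']$, and it takes the set of matching spheres onto the set of matching spheres.

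Explicitly, $\phi$ takes $\Sigma_{ij}$ to $\Sigma'_{ij}$, where we orient the vanishing cycles $\delta_j$ and $\delta'_j$ so that $\omega$ and $\omega'$ have equal periods on them. So $\phi$ does not depend on the choice of biholomorphism, and it is locally constant as $m$ and $m'$ vary.

\begin{prop} \label{transport}
If $m$ and $m'$ lie over the same point $b \in B^*$, then $\phi$ is a Hodge isometry, and it is given by parallel transport along a path in $M$.
\end{prop}
\begin{proof}
Choose holomorphic sections of $\rho$ through $m$ and $m'$, defined on a ball around $b$. They give two families over the ball. Both have surjective Kodaira--Spencer maps, because the fibers of $\rho$ are tangent to $\PGL_3$-orbits. The map $\phi$ extends to a flat isometry between their variations of Hodge structure, preserving $\Fil^3$ at every point. Since $H^1(T_X) \cong \Hom(H^{3,0},H^{2,1})$, the bundle $\Fil^2$ is spanned by $\Fil^3$ and its first derivatives. Also $\Fil^1 = (\Fil^3)^\perp$. So $\phi$ preserves the whole Hodge filtration.

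Now $M^\circ$ is connected. Let $\psi$ be parallel transport along any path in $M^\circ$ from $m$ to $m'$. Along the path the fourteen critical values move by an isotopy of the plane, which carries arcs and vanishing cycles with it. So $\psi$, like $\phi$, takes the set of matching spheres onto the set of matching spheres. Thus $\psi^{-1}\phi$ normalizes $\Gamma_m$. By Proposition \ref{gamma} it lies in $\Gamma_m$, so it is the monodromy of a loop in $M$.
\end{proof}

This proves part (a) of the Main Theorem: the even cohomology is all of type $(p,p)$, and parallel transport over $M$ preserves the cup product and a relatively ample class.

\begin{lem} \label{endos}
For very general $b \in B^*$, every Hodge endomorphism of $H^3(X_{b,A},\Q)$ is a scalar.
\end{lem}
\begin{proof}
At a very general point of $M$, a Hodge endomorphism commutes with a finite-index subgroup of the monodromy group \cite[Prop.~7.5]{deligne}. By Proposition \ref{gamma} such a subgroup is Zariski dense in $\Sp_{24}$, so the endomorphism is a scalar. Over $B^*$, the variation of Hodge structure is locally pulled back along the smooth map $\rho$, so the same holds at very general $b$.
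\end{proof}

\subsection{Analysis of genus-1 invariants}

Categorical enumerative invariants, introduced by Costello \cite{costello} and C\u ald\u araru and Tu \cite{ct}, are attached to a smooth and proper dg category with a Calabi--Yau structure and a splitting of its non-commutative Hodge filtration. Let $X$ be a Calabi--Yau 3-fold. For $D^b_\text{coh}(X)$, a volume form $\Omega$ gives the Calabi--Yau structure, and complex conjugation gives the splitting. We need only the invariant of genus 1 with one insertion:
\[ \theta_X(v) := \langle v(\Omega) \rangle_{1,1}, \qquad v \in H^1(T_X) = \Hom(H^{3,0}(X), H^{2,1}(X)). \]
This is linear in $v$, and in genus 1 it is unchanged by rescaling $\Omega$. We use the following two properties and nothing else about its definition.

\begin{thm} \label{cei} \
\begin{enumerate}
\item \textup{(Amorim and Tu \cite[Thm.~1.1]{amorim_tu})} An equivalence $D^b_\text{coh}(X) \cong D^b_\text{coh}(Y)$ of Calabi--Yau 3-folds induces an isomorphism of Hodge structures $\Phi\colon H^3(X,\Q) \to H^3(Y,\Q)$ such that $\theta_Y(\Phi v \Phi^{-1}) = \theta_X(v)$ for all $v$.
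\item \textup{(Shen and Tu \cite[Thm.~7.13]{shen_tu})} On the base of a miniversal family of Calabi--Yau 3-folds, the $\theta_X$ make up a $C^\infty$ form $\sum \theta_i\, dz^i$ that satisfies the genus-1 holomorphic anomaly equation of \cite{bcov}:
\begin{equation} \label{hae}
\partial_{\bar\jmath}\, \theta_i = \tfrac12 C_{ikl} \bar C_{\bar\jmath}^{kl} - \left( \tfrac{\chi}{24} - 1 \right) G_{i\bar\jmath}.
\end{equation}
Here $C$ is the Yukawa coupling, $G$ is the Weil--Petersson metric, and $\chi$ is the Euler characteristic.\footnote{The sign of $\chi$ and the overall normalization of $\theta$ depend on conventions. Neither affects our argument.}
\end{enumerate}
\end{thm}

The theorem cited in (a) says that the invariants are preserved by any Morita equivalence that matches the Calabi--Yau structures and the splittings. A derived equivalence has a Fourier--Mukai kernel, so it is a Morita equivalence, and we can use it to transport $\Omega$. It matches the splittings because the rational structure on cohomology is intrinsic to the category, by Blanc \cite{blanc}. This application is also made in \cite{amorim_tu}.

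In terms of Hodge norms, the two Hermitian forms $C\bar C$ and $G$ in \eqref{hae} are
\[ \lVert v\colon H^{2,1} \to H^{1,2} \rVert^2 \qquad\text{and}\qquad \lVert v\colon H^{3,0} \to H^{2,1} \rVert^2. \]
For our 3-folds $\chi = 0$, so the right-hand side of \eqref{hae} is positive definite. Composing $\theta_{X_m}$ with the Kodaira--Spencer map, we get a $(1,0)$-form $\theta$ on all of $M$. It is locally pulled back from the base of a miniversal family, so it is $C^\infty$ and has the following property:
\begin{itemize}
\item[$(*)$] Up to a fixed non-zero constant, $\bar\partial\theta$ is a semipositive $(1,1)$-form that depends only on the polarized variation of Hodge structure, and that is positive on every tangent vector with non-zero Kodaira--Spencer class.
\end{itemize}

\begin{lem} \label{difference}
Let $\ell$ and $\ell'$ be holomorphic sections of $\rho$ over a ball in $B^*$. Then $\ell^*\theta - \ell'^*\theta$ is a holomorphic 1-form. It vanishes at every point $b$ as in Lemma \ref{endos} for which $X_{\ell(b)}$ and $X_{\ell'(b)}$ are derived equivalent.
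\end{lem}
\begin{proof}
The two polarized variations of Hodge structure are identified by $\phi$, so the first claim follows from $(*)$. For the second, let $\Phi$ be as in Theorem \ref{cei}(a). By Lemma \ref{endos} it is a scalar multiple of $\phi$. If a tangent vector at $b$ has Kodaira--Spencer class $v$ in the first family, then because $\phi$ is flat, its class in the second is $\phi v \phi^{-1} = \Phi v \Phi^{-1}$. So the two forms take the same value on it.
\end{proof}

If $\ell$ and $\ell'$ correspond to the same subgroup $A \subset E$, then their fibers are isomorphic, so $\ell^*\theta = \ell'^*\theta$ on a dense set and hence everywhere. Thus locally on $B^*$ we have twelve well-defined forms $\theta_A$, whose differences are holomorphic.

\subsection{End of the proof} \label{end}

\begin{prop} \label{not_all_equal}
The twelve forms $\theta_A$ are not all equal on any open subset of $B^*$.
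\end{prop}
\begin{proof}
Suppose they were. Then by analytic continuation of their differences they would be equal throughout $B^*$.

First we descend $\theta$. Let $W' \subset W$ be the largest Zariski open set over which $N \to W$ is smooth, and let $B' = B \cap (W' \times \C)$; note that this contains points with $a = 0$. Because $B^*$ is dense, any two local sections of $\rho$ over $B'$ pull $\theta$ back to the same form. So we get a $C^\infty$ form $\theta_B$ on $B'$. Every tangent vector to $\rho^{-1}(B')$ outside $\ker d\rho$ is tangent to a local section, so
\begin{equation} \label{descent}
\theta = \rho^*\theta_B \qquad \text{on } \rho^{-1}(B').
\end{equation}

Next we find a complete curve. Given polynomials $P_4$ and $P_6$ in two variables, of degrees at most 4 and 6, define
\[ c(\mu,\nu) = \bigl( P_4(\mu t, \nu t),\ P_6(\mu t, \nu t),\ 0 \bigr), \qquad (\mu,\nu) \in \C^2 \setminus 0. \]
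Start with the choice that gives
\[ g_2 = \mu^4 t^4, \qquad g_3 = 1 + \mu^5 t^5 + \nu^6 t^6. \]
We check that $c$ takes values in $B$. Equation \eqref{jacobian} is minimal, because $g_2$ and $g_3$ have no common root if $\mu \ne 0$, and $g_3$ has simple roots if $\mu = 0$. We have
\[ \Delta = (4\mu^{12} + 27\nu^{12})\, t^{12} + 54 \mu^5 \nu^6\, t^{11} + \dotsb + 27, \]
so $\deg\Delta \ge 11$ and $\Delta(0) \ne 0$, as required. Moreover the fiber $E$ at infinity is $y^2 = x^3 + \mu^4 x + \nu^6$, whose $j$-invariant is not constant. These conditions depend only on $(\mu:\nu) \in \P^1$, so by compactness they survive a small perturbation of $P_4$ and $P_6$. We choose a perturbation for which $c(1,0) \in B'$.

Multiplying $(\mu,\nu)$ by $\lambda$ replaces $g_i(t)$ with $g_i(\lambda t)$. This action of $\C^*$ on $W$ lifts to $N$ as $(u,s) \mapsto (\lambda u, \lambda^5 s)$, so it preserves $W'$. Thus $c(\mu,\nu) \in B'$ for all $(\mu:\nu)$ outside a finite set $Z \subset \P^1$. When $a = 0$, replacing $s$ by $\lambda^5 s$ in \eqref{X} does not change a family of 3-folds up to local isomorphism, even if $\lambda$ is a non-vanishing holomorphic function of the parameters. So by \eqref{descent}, the form $c^*\theta_B$ descends to a $C^\infty$ $(1,0)$-form $\vartheta$ on $\P^1 \setminus Z$.

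By $(*)$, the form $d\vartheta = \bar\partial\vartheta$ is a non-zero constant times a semipositive form. It is not identically zero: otherwise the local lifts of $c$ to $M$ would give trivial families, and by Proposition \ref{birational} the $j$-invariant of $E$ would be constant. So if we remove discs of radius $r$ around the points of $Z$, then the integral of $d\vartheta$ over what remains is bounded away from zero as $r \to 0$.

On the other hand, let $z$ be a coordinate centered at a point of $Z$. Lift a small $z$-disc to $\C^2 \setminus 0$ and map it to $B$ by $c$. The pullback of $M$ to this disc is flat and surjective over it by Lemma \ref{parameters}, so it contains a germ of a curve that meets the central fiber without lying in it. Normalizing this germ, we get a holomorphic lift $\ell$ to $M$ after a base change $z = w^n$. (When $\deg \Delta = 11$, this step selects a Halphen surface whose multiple fiber is nodal.) By \eqref{descent}, the pullback of $\vartheta$ to the punctured $w$-disc is $\ell^*\theta$, which is $C^\infty$ across $w = 0$. Hence
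\[ \oint_{|z| = r} \vartheta = \frac1n \oint_{|w| = r^{1/n}} \ell^*\theta \longrightarrow 0 \qquad \text{as } r \to 0. \]
This contradicts Stokes' theorem.
\end{proof}

We can now prove part (c) of the Main Theorem. Write $A \sim A'$ if $\theta_A = \theta_{A'}$ near a given point of $B^*$. This equivalence relation is preserved by analytic continuation, so it is invariant under the monodromy of the elliptic curves $E$ over $B^*$. That monodromy group is $\SL_2(\Z)$, because the Weierstrass coefficients of $E$ are two of the coordinates on the Zariski open set $B^* \subset \C^{13}$.

Call $A$ and $A'$ \emph{complementary} if $A + A' = E[6]$. The set of twelve subgroups is $\P^1(\F_2) \times \P^1(\F_3)$, and two of them are complementary when they differ in both coordinates. So $\SL_2(\Z)$ acts transitively on complementary pairs, and any two subgroups have a common complement. If one complementary pair were equivalent, then all twelve subgroups would be, contrary to Proposition \ref{not_all_equal}.

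Thus for complementary $A$ and $A'$, the holomorphic form $\theta_A - \theta_{A'}$ vanishes only on a proper analytic subset. We take ``very general'' to mean that $b$ avoids these subsets and satisfies Lemma \ref{endos}. Then by Lemma \ref{difference}, the 3-folds $X_{b,A}$ and $X_{b,A'}$ are not derived equivalent. Finally, given $X_1 = X_{b,\langle\tau\rangle}$, extend $\tau$ to a basis $\tau, \tau'$ of $E[6]$. The subgroups $\langle\tau\rangle$, $\langle\tau'\rangle$, and $\langle\tau+\tau'\rangle$ are pairwise complementary, so we can let the last two define $X_2$ and $X_3$. \qed

\begin{rmk}
Let $\tau_\text{BCOV}$ be the analytic torsion invariant of Fang, Lu, and Yoshikawa \cite{fly}. Their curvature formula shows that $\partial\log\tau_\text{BCOV}$ also satisfies $(*)$, so the argument of this section applies to it in place of $\theta$. Without using Theorem \ref{cei}, we find that for complementary $A$ and $A'$ the ratio $\tau_\text{BCOV}(X_{b,A})/\tau_\text{BCOV}(X_{b,A'})$ is not constant. So our 3-folds agree in genus 0 and differ in genus 1, as Aspinwall and Morrison \cite{am} predicted for their non-simply connected ones.
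\end{rmk}

\end{document}
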